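# Slice theorem and conical structure for the Einstein constraints without constant mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the constant mean curvature hypothesis from the theorem of Arms, Fischer, Marsden and Moncrief on spatially compact vacuum spacetimes. Two results enter the proof. First, by means of the Nash–Moser theorem, we construct a slice for the deformations of a Cauchy surface, for any cosmological constant $\Lambda$. Second, we show that a spatially compact globally hyperbolic spacetime with nonnegative timelike Ricci curvature is a static product unless the identity component of its isometry group is compact. For $\Lambda\le0$, it follows that the solution set of the constraints is a quadratic cone near every solution that does not develop into a static product, and that these solutions are stratified by their symmetry. Finally, in dimension four we prove that a linearized solution is integrable if and only if its Taub charges vanish. This holds on every spatially compact vacuum background with $\Lambda\le 0$, and on de Sitter space.

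**Keywords:** Einstein constraints, linearization stability, slice theorem, Nash–Moser theorem, Lorentzian splitting

**MSC:** 83C05 (58D19, 58C15, 53C50)

## 1 Introduction

In the classical papers [13, 2], Arms, Fischer, Marsden and Moncrief determine the local structure of the space of four-dimensional vacuum spacetimes containing a compact Cauchy surface of constant mean curvature (CMC). This space is a manifold near a spacetime without Killing fields, and a quadratic cone otherwise. In particular, a solution of the linearized equations is tangent to a curve of exact solutions precisely when certain quadratic quantities, the Taub charges, vanish. On this basis, Isenberg and Marsden [20] obtained a slice theorem and a stratification by symmetry type.

The vanishing of the Taub charges is necessary whatever the mean curvature [23]. The proof of sufficiency, however, depends on the CMC hypothesis, and spacetimes without CMC Cauchy surfaces exist; see Bartnik [3] for dust and Chruściel, Isenberg and Pollack [10] for vacuum. To our knowledge, it has remained open whether obstructions of higher order can occur in general. Later work on the solution set concerns other questions, such as the removal of Killing fields by perturbation [4] and the global topology [16].

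Our purpose is to settle this question. Three difficulties arise.

- The deformations of a Cauchy surface lose derivatives, and they do not form a group acting on initial data. Thus slice theorems for group actions do not apply directly.
- The constraint associated with a Killing field is the momentum map of a linear action when that field is tangent to the Cauchy surface. On a CMC surface, tangency follows from the maximum principle, except in the static case. On a general surface it fails.
- Lorentzian isometry groups need not act properly, even if the Cauchy surfaces are compact. For example, no Cauchy surface of de Sitter space is invariant under the connected isometry group.

We overcome the first difficulty with the method of Diez and Rudolph [12]. They obtain the family of inverses required by the Nash–Moser theorem from the linearized action at a single point, by writing the derivative in a moving frame. They use a local addition for the charts, Glöckner's theorem for finite-dimensional directions, and averaging over the compact stabilizer. For us, the moving frame is given by lapse and shift along the deformed hypersurface. The outcome is Theorem 3.1, a slice theorem for arbitrary vacuum data on a closed manifold.

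In [12], compactness of the stabilizer comes from the assumed properness of the action. Here it has to be proved. Theorem 4.1 shows that, if the timelike Ricci curvature is nonnegative, the connected isometry group is compact unless the spacetime splits. An invariant Cauchy surface can then replace the CMC surface.

In the last part, we derive the conical normal form (Theorem 5.1), the stratification (Theorem 5.2), and the sufficiency of the Taub conditions (Theorem 5.6).

## 2 Vacuum initial data

Throughout, $\Sigma$ is a closed connected manifold of dimension $n\ge3$, and all fields are smooth. A Lorentzian metric is *vacuum* if $\mathrm{Ric}=\frac{2\Lambda}{n-1}\mathbf g$. A *diffeomorphism* between subsets of Fréchet spaces is a bijection which, like its inverse, extends to a smooth map on an open neighborhood.

We use two inversion theorems. By the Nash–Moser theorem [18, III.1.1.1], a tame smooth map is a local diffeomorphism if its derivatives admit a tame smooth family of inverses. By Glöckner's theorem [17], the usual implicit function theorem holds for finitely many smooth equations in finitely many unknowns with a locally convex parameter.

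### 2.1 The constraints

Let $E$ be the Fréchet space of pairs consisting of a symmetric covariant 2-tensor and a symmetric contravariant 2-tensor density. It carries the symplectic form
$$\omega\big((h,p),(h',p')\big)=\int_\Sigma p'\cdot h-p\cdot h'.$$
Let $P\subseteq E$ be the open set of pairs $x=(g,\pi)$ with $g$ positive definite, and put $F=C^\infty(\Sigma)\oplus\mathfrak X(\Sigma)$. For a lapse and shift $\xi=(N,Y)\in F$, define
$$\Phi_\xi(x)=\int_\Sigma N\Big(\frac{|\pi|^2-\frac1{n-1}(\operatorname{tr}\pi)^2}{\mu_g}-(R_g-2\Lambda)\mu_g\Big)+\pi\cdot L_Yg .$$
The *constraint set* is $C=\{x\in P:\Phi_\xi(x)=0\text{ for all }\xi\}$. The Hamiltonian vector field $A_x\xi$, defined by $\omega(A_x\xi,\cdot)=D\Phi_\xi(x)$, has the form
$$A_x(N,Y)=\big(2Nk+L_Yg,\ (\operatorname{Hess}N-(\Delta N)g)^\sharp\mu_g+L_Y\pi+Nc\big).\tag{2.1}$$
Here $\pi=(k-(\operatorname{tr}k)g)^\sharp\mu_g$, and $c$ is a tensor density depending on $x$.

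A spacelike embedding $e$ of $\Sigma$ into a spacetime with metric $\mathbf g$ induces data $e^\star\mathbf g\in P$, where $k$ is the second fundamental form for the future unit normal $\nu$. The frame $(N,Y)\mapsto N\nu+Te(Y)$ identifies $F$ with the vector fields along $e$.

In this frame, the derivative $A_{\mathbf g,e}$ of $e\mapsto e^\star\mathbf g$ is again of the form (2.1). It differs from $A_{e^\star\mathbf g}$ only by a term in $c$ that is linear in $\mathrm{Ric}-\frac{2\Lambda}{n-1}\mathbf g$. For vacuum metrics, this is the content of the ADM equations.

### 2.2 Generalities on the Cauchy problem

A globally hyperbolic spacetime with Cauchy surfaces diffeomorphic to $\Sigma$ can be written as
$$M=\mathbb R\times\Sigma,\qquad \mathbf g=-\beta\,dt^2+g_t,\tag{2.2}$$
where the level sets of $t$ are Cauchy surfaces [5]. A *slab* is a subset $U=(t_-,t_+)\times\Sigma$ with $t_\pm$ finite. A *Cauchy embedding* is a parametrization of a spacelike Cauchy surface by $\Sigma$. Sliding along the $t$-lines shows that any two such surfaces have homotopic parametrizations.

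Fix $x_0\in C$. Let $(M,\mathbf g_0)$ be its maximal globally hyperbolic development, with Cauchy embedding $i$. A *linearized solution* $h$ is a solution of the vacuum equations linearized at $\mathbf g_0$. It is *pure gauge* if $h=L_Z\mathbf g_0$, and $i^\star h$ denotes its linearized data. We need the following standard facts, whose proofs do not depend on $n$ or $\Lambda$.

**(C1)** Every globally hyperbolic vacuum development of $x\in C$ embeds isometrically into the maximal one, respecting the time orientation and the embedding of $\Sigma$ [8].

**(C2)** Restriction to $i(\Sigma)$ identifies the algebra $\mathfrak k$ of Killing fields of $M$ with $\ker A_{x_0}$ [23]. These fields are complete [9]. Thus $\mathfrak k$ is the Lie algebra of the identity component $K$ of the isometry group.

**(C3)** For every slab $U\supseteq i(\Sigma)$, there is a smooth map $x\mapsto\mathbf g_x$ from a neighborhood of $x_0$ in $P$ to the metrics on $\overline U$, with $\mathbf g_{x_0}=\mathbf g_0$ and $i^\star\mathbf g_x=x$. It sends $C$ to vacuum metrics. Its derivative at $x_0$ sends $\ker D\Phi(x_0)$ to linearized solutions.

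**(C4)** On $M$, or on such a slab, $h\mapsto i^\star h$ induces a bijection from linearized solutions modulo pure gauge onto $\ker D\Phi(x_0)/\operatorname{im}A_{x_0}$ [13].

The map in (C3) is obtained by solving the reduced equations in the wave map gauge with target $\mathbf g_0$. It is defined on the whole slab by Cauchy stability [19, Sections 7.5–7.6], [7]. Solutions of quasilinear wave equations depend smoothly on parameters, so the map preserves smooth curves. In Fréchet spaces this is equivalent to smoothness.

### 2.3 Taub charges

Let $X\in\mathfrak k$ have lapse and shift $\xi$ along $i$. The *Taub charge* of $u\in\ker D\Phi(x_0)$ and the *Taub cone* are
$$Q_X(u)=\tfrac12D^2\Phi_\xi(x_0)(u,u),\qquad \mathcal Q=\{u\in\ker D\Phi(x_0):Q_X(u)=0\text{ for all }X\in\mathfrak k\}.$$

The number $Q_X(i^\star h)$ depends neither on $i$ nor on the gauge [23, 13]. Indeed, let $T$ be the second-order term of $\mathrm{Ein}+\Lambda\mathbf g$ along $\mathbf g_0+\lambda h$. Up to a constant factor, the charge is the flux of the divergence-free current $T(X,\cdot)$. Gauge invariance follows by cutting off a gauge field between two Cauchy surfaces.

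The charges generate the action of $\mathfrak k$ on linearized solutions [23]:
$$\omega(i^\star L_Xh,u')=D^2\Phi_\xi(x_0)(i^\star h,u'),\qquad u'\in\ker D\Phi(x_0).\tag{2.3}$$
To see this, let $x_\lambda$ be the data of $\mathbf g_0+\lambda h$, and let $\xi_\lambda$ be the lapse and shift of $X$ for this metric. Moving $i$ along $X$ changes $x_\lambda$ at the rate $A_{x_\lambda}\xi_\lambda+O(\lambda^2)$. Now pair with $u'$ and differentiate in $\lambda$.

**Definition 2.1.** A linearized solution $h$ is *integrable* if $i^\star h$ is the velocity at $x_0$ of a smooth curve in $C$.

By (C3) and (C4), it is equivalent to require that on every slab $h$ be the velocity of a smooth curve of vacuum metrics. Since $D\Phi_\xi(x_0)=0$ for $\xi\in\ker A_{x_0}$, differentiating $\Phi_\xi$ twice along a curve in $C$ shows that an integrable $h$ has vanishing charges.

## 3 Slice theorem

Let $j$ be a second Cauchy embedding, homotopic to $i$, and put $y_0=j^\star\mathbf g_0=(g_0,\pi_0)$. We construct the slice at $y_0$ and use it to describe $C$ near $x_0$. The freedom in the choice of $j$ will be exploited in Section 5.

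### 3.1 The infinitesimal slice

Use $g_0$ to define $L^2$-products on $E$ and $F$, and to regard $\Phi$ as a map $P\to F$. Write $\omega=\langle\mathbb J\,\cdot,\cdot\rangle$, so that $\mathbb J$ is orthogonal and $\mathbb J^2=-1$. Then $D\Phi(y)=-A_y^*\mathbb J$.

Put $A=A_{y_0}$, identify $\mathfrak k$ with $\ker A$, and let $\mathrm{pr}$ be the orthogonal projection of $F$ onto $\mathfrak k$. Deformations of $j$ preserve the constraints, so $A^*\mathbb JA=0$.

By Lemma A.1, the operator $A^*A+\mathrm{pr}$ has a continuous inverse $G$. Hence $AGA^*$ is a continuous projection onto $\operatorname{im}A$ with kernel $\ker A^*$. This yields Moncrief's orthogonal decomposition
$$E=\operatorname{im}A\oplus W\oplus V,\qquad W=\mathbb J\operatorname{im}A,\qquad V=\ker A^*\cap\ker A^*\mathbb J .$$
It satisfies
$$\ker D\Phi(y_0)=\operatorname{im}A\oplus V,\qquad \omega(W,W\oplus V)=0,\qquad\omega(\operatorname{im}A,V)=0.\tag{3.1}$$
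Since $\mathbb JV=V$, the form $\omega$ is weakly nondegenerate on $V$. Our slice is the affine space
$$S=y_0+\ker A^*=y_0+(W\oplus V).$$

### 3.2 General slice theorem

Fix a slab $U$ containing a homotopy from $j$ to $i$. Let $x\mapsto\mathbf g_x$ and $y\mapsto\mathbf g'_y$ be the maps (C3) for $i$ and $j$, respectively. For $\mathbf g$ near $\mathbf g_0$, the spacetime $(U,\mathbf g)$ is globally hyperbolic, and embeddings near $i$ or $j$ are Cauchy embeddings.

The exponential map of $\mathbf g_0$ is a local addition. It gives tame charts $\xi\mapsto i_\xi$ and $\xi\mapsto j_\xi$, modeled on $F$, of the manifold of embeddings. Let $\mathfrak m$ be the orthogonal complement of $\ker A_{x_0}$ in $F$.

**Theorem 3.1 (Slice theorem).** *The map $(\xi,s)\mapsto i_\xi^\star\mathbf g'_s$ is a diffeomorphism from a neighborhood of $(0,y_0)$ in $\mathfrak m\times(S\cap C)$ onto a neighborhood of $x_0$ in $C$.*

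To invert this map, we first find a hypersurface with data $s\in S$ in the development of $x$. Then we locate the original hypersurface in the development of $s$. The next two lemmas carry out these steps.

**Lemma 3.2.** *There is a smooth family of embeddings $e(\kappa,\mathbf g)$, defined for $\kappa\in\mathfrak k$ near $0$ and $\mathbf g$ near $\mathbf g_0$, with the following properties.*

1. *An embedding $j_\zeta$ near $j$ satisfies $j_\zeta^\star\mathbf g\in S$ if and only if it belongs to the family $e(\cdot,\mathbf g)$. Its parameter is then $\kappa=\mathrm{pr}\,\zeta$.*
2. *We have $e(0,\mathbf g_0)=j$, and $\partial_\kappa e(0,\mathbf g_0)$ is the inclusion $\mathfrak k\to F$.*

*Proof.* The map
$$\Gamma(\zeta,\mathbf g)=A^*(j_\zeta^\star\mathbf g-y_0)+\mathrm{pr}\,\zeta$$
is built from compositions and differential operators, so it is tame smooth [18, II.2]. In the lapse and shift frame along $e=j_\zeta$, its partial derivative in $\zeta$ is
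$$A^*A_{\mathbf g,e}+\mathrm{pr}\circ m_{\mathbf g,e},$$
where $m_{\mathbf g,e}$ is a bundle automorphism close to the identity. By (2.1) and Lemma A.1, these operators have a tame smooth family of inverses near $(0,\mathbf g_0)$. The Nash–Moser theorem shows that $(\zeta,\mathbf g)\mapsto(\Gamma,\mathbf g)$ is a local diffeomorphism.

Define $e(\kappa,\mathbf g)$ by $\Gamma=\kappa$. Since $\operatorname{im}A^*\perp\mathfrak k$, we have $\Gamma\in\mathfrak k$ exactly when $j_\zeta^\star\mathbf g\in S$. This gives (1). Assertion (2) follows from $(A^*A+\mathrm{pr})\kappa=\kappa$. ∎

**Lemma 3.3.** *There is a smooth map $\mathcal T(\mathbf g,\mathbf g';e,e';a)$ with values in embeddings, defined near $(\mathbf g_0,\mathbf g_0;j,j;i)$ and equal to $i$ there, with the following property. Let $\iota$ and $\iota'$ be open isometric embeddings of $(U,\mathbf g)$ and $(U,\mathbf g')$ into one spacetime, both preserving time orientation. If $\iota\circ e=\iota'\circ e'$, then*
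$$\iota\circ a=\iota'\circ\mathcal T(\mathbf g,\mathbf g';e,e';a).$$

*Proof.* Using the local addition, deform the given homotopy into a homotopy $c(r,p)$ from $e$ to $a$ that depends smoothly on $(e,a)$. Parallel transport the velocity of $c(\cdot,p)$ back to $e(p)$, using $\mathbf g$. Carry the resulting curve of vectors to $e'(p)$ by the lapse and shift frames of $(e,\mathbf g)$ and $(e',\mathbf g')$. Let $c'(\cdot,p)$ be the curve from $e'(p)$ whose velocity, transported back using $\mathbf g'$, is this curve of vectors.

This defines $c'$ by an ordinary differential equation. At the base point its solution is the given homotopy. Hence, for nearby arguments, $c'$ exists on $[0,1]\times\Sigma$ and depends smoothly on them. Put $\mathcal T=c'(1,\cdot)$. If $\iota\circ e=\iota'\circ e'$, then $\iota\circ c$ and $\iota'\circ c'$ solve the same initial value problem. ∎

*Proof of Theorem 3.1.* For $x\in P$ near $x_0$ and small $\kappa$, set
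$$e=e(\kappa,\mathbf g_x),\qquad s(\kappa,x)=e^\star\mathbf g_x\in S,\qquad i_{\xi(\kappa,x)}=\mathcal T(\mathbf g_x,\mathbf g'_{s(\kappa,x)};e,j;i).$$

We first compute $\partial_\kappa\xi$ at $(0,x_0)$. There $\partial_\kappa s=A|_{\mathfrak k}=0$. For $\varphi\in K$ near the identity, Lemma 3.3 with $\iota=\varphi^{-1}$ gives
$$\mathcal T(\mathbf g_0,\mathbf g_0;\varphi\circ j,j;i)=\varphi^{-1}\circ i.$$
Thus $\partial_\kappa\xi$ sends a Killing field $X$ to the lapse and shift of $-X$ along $i$. It is therefore an isomorphism onto $\ker A_{x_0}$. By Glöckner's theorem, the condition $\xi(\kappa,x)\in\mathfrak m$ has a locally unique smooth solution $\kappa(x)$. We obtain a smooth map
$$\Theta(x)=\big(\xi(\kappa(x),x),\,s(\kappa(x),x)\big)\in\mathfrak m\times S.$$

Let $x\in C$ and $\Theta(x)=(\xi,s)$. Then $s\in C$, and both $(U,\mathbf g_x,e)$ and $(U,\mathbf g'_s,j)$ are vacuum developments of $s$. By (C1) and Lemma 3.3, $i_\xi^\star\mathbf g'_s=i^\star\mathbf g_x=x$.

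Conversely, let $(\xi,s)\in\mathfrak m\times(S\cap C)$ be near $(0,y_0)$, and put $x=i_\xi^\star\mathbf g'_s\in C$. By (C1), there are embeddings $\iota,\iota'$ of $(U,\mathbf g_x)$ and $(U,\mathbf g'_s)$ with $\iota\circ i=\iota'\circ i_\xi$. Lemma 3.3, with the roles of $i$ and $j$ exchanged, provides an embedding $e$ near $j$ with $\iota\circ e=\iota'\circ j$. Hence $e^\star\mathbf g_x=s$, and $e=e(\kappa,\mathbf g_x)$ for some small $\kappa$.

Applying Lemma 3.3 once more gives $\iota'\circ i_{\xi(\kappa,x)}=\iota\circ i=\iota'\circ i_\xi$. Thus $\xi(\kappa,x)=\xi\in\mathfrak m$. It follows that $\kappa=\kappa(x)$ and $\Theta(x)=(\xi,s)$. ∎

### 3.3 The constraints on the slice

Part (3) of the following proposition is the argument of Arms, Marsden and Moncrief [1].

**Proposition 3.4.** *There are smooth maps $w:V\to W$ and $f:V\to\mathfrak k$, defined near $0$ and vanishing there together with their first derivatives, with the following properties. Write $y(v)=y_0+v+w(v)$ and $f_X=\langle f,X\rangle$.*

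1. *The map $y$ is a diffeomorphism from a neighborhood of $0$ in $f^{-1}(0)$ onto a neighborhood of $y_0$ in $S\cap C$. Moreover, $\frac12D^2f_X(0)(v,v)=Q_X(v)$.*
2. *The germs of $w$ and $f$ are equivariant under every compact subgroup of $K$ preserving $j(\Sigma)$.*
3. *If $X\in\mathfrak k$ is tangent to $j(\Sigma)$, then $f_X(v)=Q_X(v)=\frac12\omega(L_Xv,v)$.*

*Proof.* Consider the equation
$$(1-\mathrm{pr})\,\Phi(y_0+v+\mathbb JA\zeta)+\mathrm{pr}\,\zeta=0$$
for $\zeta\in F$, with parameter $v\in E$. At the point $y=y_0+v+\mathbb JA\zeta$, its derivative in $\zeta$ is $A_y^*A+\mathrm{pr}(1-A_y^*A)$. Lemma A.1 and the Nash–Moser theorem give a locally unique smooth solution $\zeta(v)$. For $v\in V$, put $w(v)=\mathbb JA\zeta(v)$ and $f(v)=\mathrm{pr}\,\Phi(y(v))$.

The operator $\mathbb JA$ maps $\mathfrak k^\perp$ isomorphically onto $W$. Hence $y$ parametrizes $S\cap C$ as claimed, with inverse given by the projection to $V$. The statements on derivatives follow from $D\Phi(y_0)V=0$ and $\mathrm{pr}\,D\Phi(y_0)=0$. Uniqueness gives (2).

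Let $X$ be tangent to $j(\Sigma)$. Then $\Phi_X(y)=\frac12\omega(L_Xy,y)$ and $L_Xy_0=0$, so
$$\Phi_X(y_0+u)=\tfrac12\omega(L_Xu,u).$$
The operator $L_X$ preserves $V$ and $W$. Insert $u=v+w(v)$. By (3.1), all terms containing $w(v)$ vanish. ∎

**Corollary 3.5.** *The map $\Psi(\xi,v)=i_\xi^\star\mathbf g'_{y(v)}$ restricts to a diffeomorphism from a neighborhood of $0$ in $\mathfrak m\times f^{-1}(0)$ onto a neighborhood of $x_0$ in $C$. Its derivative $\mathcal L=D\Psi(0)$ is an isomorphism $\mathfrak m\times V\to\ker D\Phi(x_0)$, and $Q_X(\mathcal L(\xi,v))=Q_X(v)$.*

*Proof.* The first claim combines Theorem 3.1 and Proposition 3.4. By (C3), $\mathcal L(\xi,v)=A_{x_0}\xi+i^\star h$, where $h$ is a linearized solution with $j^\star h=v$. Applying (C4) to $i$ and to $j$ shows that $\mathcal L$ is bijective. It is an isomorphism by the open mapping theorem. The last claim is the conservation and gauge invariance of the charges. ∎

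## 4 Isometries of cosmological spacetimes

Following Bartnik [3], we call a connected globally hyperbolic spacetime *cosmological* if its Cauchy surfaces are compact and $\mathrm{Ric}(v,v)\ge0$ for all timelike $v$. Our vacuum developments are cosmological when $\Lambda\le0$. A *static product* is a spacetime of the form $(\mathbb R\times\Sigma,-dt^2+g)$.

**Theorem 4.1 (Compactness or splitting).** *If the identity component $K$ of the isometry group of a cosmological spacetime $M$ is not compact, then $M$ is a static product.*

Bartnik's splitting conjecture asserts the same conclusion for timelike geodesically complete $M$. It is known, for example, in the presence of a timelike conformal Killing field [11]. Theorem 4.1 assumes nothing about geodesic completeness or about the causal character of the Killing fields.

For the rest of this section, assume that $K$ is not compact. By the Malcev–Iwasawa theorem, some $\varphi\in K$ generates a closed infinite cyclic subgroup. Use (2.2) and identify $\Sigma$ with $\{t=0\}$.

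Let $d$ be the Lorentzian distance, which is finite and continuous. For subsets $B_1,B_2$, let $d(B_1,B_2)$ be the supremum of $d$ on $B_1\times B_2$. Every spacelike Cauchy surface $\Sigma'$ satisfies
$$d(B_1,B_2)\le d(B_1,\Sigma')+d(\Sigma',B_2),\tag{4.1}$$
as one sees by extending a causal curve from $B_1$ to $B_2$ until it meets $\Sigma'$. Hence the displacement
$$\delta(k)=d(\Sigma,\varphi^k\Sigma),\qquad k\in\mathbb Z,$$
is subadditive, and the limits $c_\pm=\lim_{k\to\infty}\delta(\pm k)/k$ exist. We show that linear growth of $\delta$ produces a timelike line, and that sublinear growth is impossible.

### 4.1 Linear displacement

We use invariant measures in the manner of Aubry–Mather theory; compare [25].

**Lemma 4.2.** *If $c_+>0$ or $c_->0$, then $M$ contains a complete timelike geodesic that maximizes between any two of its points.*

*Proof.* Replacing $\varphi$ by its inverse if necessary, assume $c_+>0$. Let $\mathcal G$ be the locally compact space of inextendible, future-directed, unit speed timelike geodesics with $\gamma(0)\in\Sigma$. Let $\theta_k(\gamma)$ be the parameter at which $\gamma$ meets $\varphi^k\Sigma$. The map
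$$\sigma(\gamma)=\varphi^{-1}\circ\gamma(\,\cdot+\theta_1(\gamma))$$
is a homeomorphism of $\mathcal G$, and the $\theta_k$ are the Birkhoff sums of $\theta_1$.

Every inextendible causal geodesic meets $\varphi\Sigma$ exactly once, and transversally. The crossing parameter is therefore a continuous function on the future causal vectors along $\Sigma$, homogeneous of degree $-1$. Consequently, $\theta_1$ vanishes at infinity on $\mathcal G$.

Let $\gamma_k\in\mathcal G$ realize $\delta(k)$. Let $\mu$ be a vague accumulation point of the uniform probability measures on the orbit segments $(\sigma^l\gamma_k)_{0\le l<k}$. Then $\mu$ is finite and $\sigma$-invariant. Since $\theta_1$ vanishes at infinity, $\int\theta_1\,d\mu=c_+$.

For $0\le l\le k$, we have
$$\delta(k)-\delta(k-l)\le\theta_l(\gamma_k)\le\delta(l).$$
Thus $\theta_l(\gamma_k)=c_+l+o(k)$, uniformly in $l$. For fixed $r$, all but $o(k)$ of the geodesics $\sigma^l\gamma_k$ therefore maximize on $[-r,r]$. The geodesics that maximize on the part of their domain lying in $[-r,r]$ form a closed subset of $\mathcal G$. Hence $\mu$-almost every geodesic maximizes on its whole domain.

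By Birkhoff's theorem, there is a set of positive measure on which $\theta_k/k$ has a positive limit as $k\to\pm\infty$. The geodesics in this set are complete. ∎

### 4.2 Sublinear displacement

Now assume $c_+=c_-=0$. For $\varepsilon>0$, define
$$u_\varepsilon(y)=\max_{k\in\mathbb Z}\big(d(\varphi^k\Sigma,y)-\varepsilon|k|\big),\qquad a_\varepsilon=\max_\Sigma u_\varepsilon=\max_{k\in\mathbb Z}\big(\delta(k)-\varepsilon|k|\big).$$
By (4.1), $d(\varphi^k\Sigma,y)\le\delta(-k)+d(\Sigma,y)$, so only finitely many $k$ contribute on a compact set. The function $u_\varepsilon$ is continuous, nonnegative, and nondecreasing along future causal curves. It satisfies
$$|u_\varepsilon\circ\varphi-u_\varepsilon|\le\varepsilon,\qquad u_\varepsilon\le a_\varepsilon+d(\Sigma,\cdot).\tag{4.2}$$
By the reverse triangle inequality,
$$u_\varepsilon(y')\ge u_\varepsilon(y)+d(y,y')\quad\text{if }u_\varepsilon(y)>0\text{ and }y'\in J^+(y).\tag{4.3}$$

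From now on, $\varepsilon$ runs through a null sequence along which maximum points of $u_\varepsilon|_\Sigma$ converge to some $q\in\Sigma$. Fix a nonempty open set $B$ with compact closure in $I^+(q)$, and put $\ell=\sup_Bd(\Sigma,\cdot)$. For small $\varepsilon$, the set $B$ lies in the future of the maximum point. Hence
$$a_\varepsilon\le u_\varepsilon\le a_\varepsilon+\ell\quad\text{on }B.\tag{4.4}$$

**Lemma 4.3.** *There are a set $B'\subseteq B$ of positive volume and an integer $k_0$ such that every point of $M$ lies in at most $k_0$ of the sets $\varphi^kB'$, $k\in\mathbb Z$.*

*Proof.* Let $b=\limsup_{\varepsilon\to0}(u_\varepsilon-a_\varepsilon)$, with values in $[-\infty,\infty)$. By (4.2), $b\circ\varphi=b$. By (4.4), $b$ is finite on $B$. Since $u_\varepsilon>0$ on $B$, the inequality in (4.3) holds there for $b$.

In local coordinates on $B$ with future timelike coordinate directions, $b$ is monotone in each variable. Such functions are differentiable almost everywhere [6]. At a point of differentiability, $db(v)\ge1$ for every future unit timelike $v$, so $\nabla b$ is timelike.

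Choose $B'\subseteq B$ of positive volume on which $\nabla b$ exists and lies in a compact set $\mathcal K$ of timelike vectors. If $\varphi^kB'$ meets $B'$, then $T\varphi^k(\mathcal K)$ meets $\mathcal K$. The isometry group acts properly on the orthonormal frame bundle, as a closed group of automorphisms of the canonical parallelism; see [22]. The frames with given timelike first vector form a compact set, so the action on timelike vectors is proper too. Thus $|k|<k_0$ for some $k_0$. ∎

We recall the volume comparison for a compact spacelike Cauchy surface $\Sigma'$ [26]. Outside the cut locus, which has measure zero, $I^+(\Sigma')$ is parametrized diffeomorphically by the normal geodesics up to their cut points. Their parameter is $\tau=d(\Sigma',\cdot)$, and the volume element is $J\,d\tau\,dA$. By the Raychaudhuri equation, $J^{1/n}$ is concave in $\tau$. Therefore
$$\partial_\tau J\le\frac n\tau J,\qquad J\le(1+\mathrm{const}\cdot\tau)^n.\tag{4.5}$$
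The same holds to the past of $\Sigma'$.

The next estimate is the central step. It is related in spirit to the Calabi–Yau lower bound on volume growth [27].

**Lemma 4.4.** *Assume that $\delta$ is unbounded, and put $B_T=\bigcup_{|k|\le T}\varphi^kB$. Then*
$$\operatorname{vol}\big(B_T\cap\{t\ge0\}\big)=O(\sqrt T)\qquad\text{as }T\to\infty.$$

*Proof.* Below, $C_1$ and $C_2$ denote constants independent of $T\ge1$, $R\ge1$ and $\varepsilon$.

Choose $t_1>0$ with $B\subseteq\Pi=\{t\le t_1\}$. Set
$$\Pi_T=\bigcup_{|k|\le T}\varphi^k\Pi,\qquad\Omega_T=\Pi_T\cap\{t\ge-1\}.$$
The set $\Pi_T$ contains $B_T$, and it contains its own causal past. The sets $\Pi\setminus\varphi^{\pm1}\Pi$ lie between two compact Cauchy surfaces, so they are relatively compact. Moreover, $\Pi_T\setminus\Pi$ is covered by $2T$ of their translates. Hence $\Omega_T$ is compact and $\operatorname{vol}\Omega_T\le C_1T$.

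Since $\delta$ is unbounded, $a_\varepsilon\to\infty$. Write $u=u_\varepsilon$ and $a=a_\varepsilon$, with $\varepsilon$ so small that $\varepsilon T\le1$ and $a>R+2$. By (4.2) and (4.4),
$$a-1\le u\le a+\ell+1\quad\text{on }B_T.$$
Let $\rho$ be the continuous function that increases linearly from $0$ to $1$ on $[a-2-R,a-2]$, decreases linearly to $0$ on $[a-2,a+\ell+2]$, and vanishes elsewhere. Let $\chi(t)$ be smooth and nondecreasing, equal to $0$ for $t\le-1$ and to $1$ for $t\ge0$.

We now decompose $\{u>0\}$ into geodesic segments. Put $u^k=d(\varphi^k\Sigma,\cdot)-\varepsilon|k|$. Let $M_k$ be the set where $u>0$ and $k$ is the smallest index with $u=u^k$.

Let $y\in M_k$, and let $y'$ lie on a maximizing geodesic from $\varphi^k\Sigma$ to $y$, with $u^k(y')>0$. For any index $l$, either $u^l(y')\le0$, or
$$u^l(y')\le u^l(y)-d(y',y)\le u^k(y)-d(y',y)=u^k(y').$$
The second inequality is strict if $l<k$. Thus $y'\in M_k$. Consequently, each normal geodesic of $\varphi^k\Sigma$, up to its cut point, meets $M_k\cap\Pi_T$ in a possibly empty interval starting at $\tau=\varepsilon|k|$. On this interval, $u=\tau-\varepsilon|k|\le\tau$.

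The function $\chi\rho(u)J$ is nonnegative and vanishes at the start of the interval, so the integral of its derivative is nonnegative. Apply (4.5), integrate over $\varphi^k\Sigma$, and sum over $k$. This gives
$$0\le\int_{\Omega_T}\rho(u)\,\partial_\tau\chi+\int_{\Omega_T}\chi\,\rho'(u)+\frac{n\operatorname{vol}\Omega_T}{a-2-R}.\tag{4.6}$$
By the choice of $\rho$, the second integral is at most
$$\frac{C_1T}R-\frac{\operatorname{vol}(B_T\cap\{t\ge0\})}{\ell+4}.$$

For the first integral, note that on $M_k$, off the cut locus,
$$\partial_\tau\chi=-\mathbf g(\nabla u^k,\nabla\chi)=\beta^{-1}\chi'(t)\,\partial_tu^k.$$
Since $u$ is monotone in $t$, the derivative $\partial_tu$ exists almost everywhere. It agrees with $\partial_tu^k$ almost everywhere on $M_k$, because $u-u^k$ attains its minimum there. Moreover, $\chi'$ is supported in the fixed compact set $\{-1\le t\le0\}$, and on every $t$-line
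$$\int\rho(u)\,\partial_tu\,dt\le\int_{\mathbb R}\rho\le R+\ell+4.$$
Hence the first integral is at most $C_2(R+\ell+4)$.

Letting $\varepsilon\to0$ in (4.6), we obtain
$$\operatorname{vol}(B_T\cap\{t\ge0\})\le(\ell+4)\Big(\frac{C_1T}R+C_2(R+\ell+4)\Big).$$
Take $R=\sqrt T$. ∎

*Proof of Theorem 4.1.* By Galloway's splitting theorem [15], a globally hyperbolic spacetime with nonnegative timelike Ricci curvature that contains a complete maximizing timelike geodesic is a static product. In view of Lemma 4.2, it remains to exclude $c_+=c_-=0$.

In that case, Lemma 4.3 gives, for every measurable set $\Omega$,
$$\sum_{k\in\mathbb Z}\operatorname{vol}(\varphi^kB'\cap\Omega)\le k_0\operatorname{vol}\Omega.\tag{4.7}$$

Suppose first that $\delta$ is bounded. By (4.1), all the sets $\varphi^kB'$ lie in $\Omega=\{y:d(\Sigma,y)+d(y,\Sigma)\le r\}$ for some $r$. This set has finite volume by (4.5), contradicting (4.7).

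Suppose now that $\delta$ is unbounded. The set
$$\Omega=\{y:t(y)\ge0,\ \min(t(\varphi y),t(\varphi^{-1}y))\le0\}$$
is compact. By (4.7) and the Borel–Cantelli lemma, for almost every $y\in B'$ only finitely many $k$ satisfy $\varphi^ky\in\Omega$.

On the other hand, (4.4) and $a_\varepsilon\to\infty$ show that $d(\Sigma,\varphi^ky)$ is unbounded in $k$. So $t(\varphi^ky)>0$ for arbitrarily large $|k|$. By the definition of $\Omega$, it follows that $t(\varphi^ky)>0$ either for all large positive $k$ or for all large negative $k$. Fatou's lemma yields
$$\liminf_{T\to\infty}\frac1T\sum_{|k|\le T}\operatorname{vol}\big(\varphi^kB'\cap\{t\ge0\}\big)\ge\operatorname{vol}B'>0.$$
By Lemmas 4.3 and 4.4, however, the sum is $O(\sqrt T)$. ∎

### 4.3 Invariant Cauchy surfaces

The following averaging argument is known; compare [24]. It requires no curvature condition.

**Lemma 4.5.** *Every compact connected group $H$ of isometries of a spatially compact globally hyperbolic spacetime preserves a spacelike Cauchy surface.*

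*Proof.* The invariant function $\bar t=\int_Ht\circ\varphi\,d\varphi$ has timelike gradient. The sets $H\cdot\{|t|\le r\}$ are compact and $H$ is connected. Hence $t\circ\varphi\to\pm\infty$ as $t\to\pm\infty$, uniformly in $\varphi\in H$. Thus every inextendible causal curve meets $\bar t^{-1}(0)$ exactly once. ∎

## 5 Conical structure and stratification

We return to $x_0\in C$ and its maximal development $M$.

### 5.1 Normal form

**Theorem 5.1 (Conical structure).** *Assume that $K$ is compact. This holds whenever $\Lambda\le0$ and $M$ is not a static product. Then there is a smooth map $\psi$ from a neighborhood of $0$ in $\ker D\Phi(x_0)$ to $P$ such that:*

1. *$\psi(0)=x_0$, and $D\psi(0)$ is the inclusion;*
2. *$\psi$ restricts to a diffeomorphism from a neighborhood of $0$ in the Taub cone $\mathcal Q$ onto a neighborhood of $x_0$ in $C$.*

*Proof.* The compactness assertion is Theorem 4.1. By Lemma 4.5, we may choose $j(\Sigma)$ to be $K$-invariant. All Killing fields are then tangent to it, so Proposition 3.4 gives $f_X=Q_X$ for all $X$. By Corollary 3.5, the map $\psi=\Psi\circ\mathcal L^{-1}$ has the required properties. ∎

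### 5.2 Stratification by symmetry

Let $\Lambda\le0$, and let $C^\circ\subseteq C$ consist of the solutions whose maximal development is not a static product. Let $C_d\subseteq C^\circ$ be the subset on which the Killing algebra has dimension $d$.

**Theorem 5.2 (Stratification).** *The set $C^\circ$ is open in $C$. The connected components of the sets $C_d$ are locally closed Fréchet manifolds. If one such component $Z$ meets the closure of another component $Z'$, then $Z\subseteq\overline{Z'}$ and $Z'\cap\overline Z=\emptyset$. Thus they form a stratification in the sense of [12].*

*Proof.* Let $x_0\in C_d$, and choose $j(\Sigma)$ to be $K$-invariant. We first determine the Killing algebra of $s=y(v)\in S\cap C$.

Suppose $A_s\zeta=0$, and put $X=\mathrm{pr}\,\zeta$. Since $S$ is $K$-invariant, $A_sX=L_Xs\in\ker A^*$. Therefore $(A^*A_s+\mathrm{pr})(\zeta-X)=0$, and Lemma A.1 gives $\zeta=X$. By equivariance of $y$,
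$$\ker A_s=\mathfrak k_v:=\{X\in\mathfrak k:L_Xv=0\}.$$
The data $\Psi(\xi,v)$ and $s$ have the same maximal development. All its Killing fields are tangent to a Cauchy surface, so it is not a static product. Hence $C^\circ$ is open.

Averaging over $K$ gives an invariant topological splitting $V=V^K\oplus V'$. Both $Q_X(v)$ and $\mathfrak k_v$ depend only on the component $v'\in V'$. Thus a neighborhood of $x_0$ in $C$ is diffeomorphic to $O\times O'$, where $O$ is a convex open subset of $\mathfrak m\times V^K$ and $O'$ is a neighborhood of $0$ in a cone in $V'$. Since $K$ is connected, $C_d$ corresponds to $O\times\{0\}$. This provides the charts and shows local closedness.

Every component $Z'$ meets $O\times O'$ in a union of sets $O\times\{v'\}$. Hence $Z\cap\overline{Z'}$ is both open and closed in $Z$. If it is nonempty and $Z\ne Z'$, then the Killing algebra on $Z'$ has strictly smaller dimension than on $Z$. This excludes $Z'\cap\overline Z\neq\emptyset$. ∎

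### 5.3 Integrability of linearized solutions

Let $h$ be a linearized solution with vanishing Taub charges. Given $j$, let $v$ be the $V$-component of $j^\star h$. By Corollary 3.5, $h$ is integrable as soon as $v$ is the velocity at $0$ of a smooth curve in $f^{-1}(0)$. Define $Q:V\to\mathfrak k$ by $\langle Q,X\rangle=Q_X$.

The isometries $\varphi$ for which $\varphi^*h-h$ is pure gauge form a closed subgroup, by (C4). We denote its identity component by $H$. Its Lie algebra is $\mathfrak h=\{X\in\mathfrak k:L_Xh\text{ is pure gauge}\}$.

**Proposition 5.3.** *For arbitrary $\Lambda$, if $H$ is compact, then $h$ is integrable.*

*Proof.* Choose $j(\Sigma)$ to be $H$-invariant, and change the gauge so that $j^\star h=v$. Then $v\in V^H$. By (2.3), $DQ_X(v)=\omega(j^\star L_Xh,\cdot)$ on $V$. By (3.1) and (C4), this vanishes exactly when $X\in\mathfrak h$. Hence $DQ(v)$ has image $\mathfrak h^\perp$. Averaging shows that it maps $V^H$ onto $(\mathfrak h^\perp)^H$.

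By parts (2) and (3) of Proposition 3.4, $f$ also maps $V^H$ into $(\mathfrak h^\perp)^H$. Choose a finite-dimensional subspace $Z\subseteq V^H$ that $DQ(v)$ maps isomorphically onto this space. The map
$$(\lambda,z)\mapsto\lambda^{-2}f(\lambda(v+z))\in(\mathfrak h^\perp)^H,\qquad z\in Z,$$
extends smoothly to $\lambda=0$, with value $Q(v+z)$. The implicit function theorem gives a smooth family of zeros $z(\lambda)$ with $z(0)=0$. The required curve is $\lambda(v+z(\lambda))$. ∎

A Ricci-flat metric is *stable* if its Lichnerowicz Laplacian $\Delta_L$ is nonnegative on transverse traceless tensors. It is *unobstructed* if every such tensor in $\ker\Delta_L$ is tangent to a smooth curve of Ricci-flat metrics. Flat metrics have both properties, because $\Delta_L=\nabla^*\nabla$ and parallel perturbations remain flat. The flat case of the next statement goes back to [13, 2].

**Proposition 5.4.** *If $M$ is the static product over a stable and unobstructed Ricci-flat metric $g_0$, then $h$ is integrable.*

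*Proof.* Take $y_0=(g_0,0)$. By (2.1), $\mathfrak k$ is spanned by $\partial_t$ and the Killing fields of $g_0$. The elements of $V$ are
$$v=\big(h_0+\alpha g_0,\ (p_0+\vartheta g_0)^\sharp\mu_{g_0}\big),$$
with $h_0,p_0$ transverse traceless and $\alpha,\vartheta\in\mathbb R$. The second variation of the total scalar curvature gives
$$Q_{\partial_t}(v)=\int_\Sigma\Big(\tfrac14\langle\Delta_Lh_0,h_0\rangle+|p_0|^2-\tfrac n{n-1}\vartheta^2\Big)\mu_{g_0}.$$

If $\vartheta=0$, then stability forces $p_0=0$ and $\Delta_Lh_0=0$. Hence $v$ is tangent to a curve $(g_\lambda,0)$ with $g_\lambda$ Ricci-flat. Such a curve lies in $C$.

If $\vartheta\ne0$, put $z=(0,g_0^\sharp\mu_{g_0})$. For tangential $X$ we have $L_Xz=0$, so Proposition 3.4 gives $f_X(\lambda(v+rz))=\lambda^2Q_X(v)=0$. The remaining equation is $\lambda^{-2}f_{\partial_t}(\lambda(v+rz))=0$. Its derivative in $r$ at $(0,0)$ is a nonzero multiple of $\vartheta$. Thus it has a smooth solution $r(\lambda)$ with $r(0)=0$. ∎

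**Proposition 5.5.** *If $M$ is four-dimensional de Sitter space, then $H$ is compact or $h$ is pure gauge.*

*Proof.* After scaling, $\mathbf g_0=\Omega^{-2}\hat{\mathbf g}$ on $(-\frac\pi2,\frac\pi2)\times S^3$, where $\hat{\mathbf g}=-d\tau^2+g_{S^3}$ and $\Omega=\cos\tau$. Since $\mathbf g_0$ is conformally flat, the linearized Weyl tensor $\mathcal W^a{}_{bcd}$ of $h$ is gauge invariant and divergence-free.

By conformal covariance, $\hat{\mathcal W}=\Omega^{-1}\mathcal W$ is divergence-free for $\hat{\mathbf g}$. Its electric and magnetic parts therefore satisfy a linear symmetric hyperbolic system whose coefficients are smooth on all of $\mathbb R\times S^3$; see [14]. Consequently, $\hat{\mathcal W}$ extends smoothly to $\mathscr I=\{\tau=\frac\pi2\}$, and it vanishes identically if it vanishes there.

Each $\varphi\in K$ extends conformally to $\mathscr I$, and this identifies $K$ with the connected Möbius group of $S^3$. Write $\varphi^*\hat{\mathbf g}=\alpha^2\hat{\mathbf g}$. For $\varphi\in H$ we have $\varphi^*\mathcal W=\mathcal W$, hence $\varphi^*\hat{\mathcal W}=\alpha^{-1}\hat{\mathcal W}$. For the positive definite norm determined by the unit normal of $\mathscr I$, this gives $|\hat{\mathcal W}|\circ\varphi=\alpha^{-3}|\hat{\mathcal W}|$. Thus the finite measure $|\hat{\mathcal W}|\,\mu_{S^3}$ on $\mathscr I$ is $H$-invariant.

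A closed noncompact group of Möbius transformations contains a sequence that converges to a constant map away from one point. It therefore preserves no nonzero finite measure without atoms. So, if $H$ is not compact, then $\mathcal W=0$, and $h$ solves the linearized constant curvature equation. On a simply connected space of constant curvature, such a tensor is pure gauge, by exactness of the Calabi complex [21]. ∎

We can now answer the question raised in the introduction.

**Theorem 5.6 (Sufficiency of the Taub conditions).** *Let $M$ be a four-dimensional maximal globally hyperbolic vacuum spacetime with compact Cauchy surfaces. Assume that $\Lambda\le0$, or that $M$ is de Sitter space. Then a linearized solution is integrable if and only if its Taub charges vanish for all Killing fields of $M$.*

*For $\Lambda\le0$, the same holds in all higher dimensions, except possibly for static products over unstable or obstructed Ricci-flat metrics.*

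*Proof.* Necessity was noted after Definition 2.1. Let $\Lambda\le0$. By Theorem 4.1, either $K$ is compact, and Proposition 5.3 applies, or $M$ is a static product. In the second case, $\Lambda=0$ and the spatial metric is Ricci-flat, hence flat if $n=3$. Then Proposition 5.4 applies. For de Sitter space, combine Propositions 5.3 and 5.5 with the fact that pure gauge solutions are integrable. ∎

**Remark 5.7.** In dimension four and for $\Lambda=0$, the only spacetimes excluded from Theorem 5.1 are flat static products. These have maximal Cauchy surfaces, so their conical structure is covered by [13, 2]. For $\Lambda>0$ and noncompact $K$, we do not claim a normal form. On such backgrounds other than four-dimensional de Sitter space, we prove integrability only under the hypothesis of Proposition 5.3.

## Appendix A. Tame inverses

Let $\kappa_1,\dots,\kappa_d$ be an orthonormal basis of $\ker A$. Let $L$ be a differential operator on $F=C^\infty(\Sigma)\oplus\mathfrak X(\Sigma)$ whose matrix entries have orders at most $\left(\begin{smallmatrix}4&3\\3&2\end{smallmatrix}\right)$. By (2.1), this includes $A^*A_{\mathbf g,e}$, $A^*A_y$ and $A_y^*A$. For $z_1,\dots,z_d\in F$, put
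$$L_z\xi=L\xi+\sum_a\langle\xi,z_a\rangle\kappa_a.$$

**Lemma A.1.** *If the coefficients of $L$ are sufficiently close to those of $A^*A$, and each $z_a$ is sufficiently close to $\kappa_a$, then $L_z$ is invertible on $F$. The map $(L,z,\eta)\mapsto L_z^{-1}\eta$ is tame smooth.*

*Proof.* Take the part of $A$ of order two in $N$ and of order one in $Y$. Its symbol at a covector $p\ne0$ is
$$\sigma(N,Y)=\big(\mathrm i(p\otimes Y^\flat+Y^\flat\otimes p),\ N(|p|^2g_0-p\otimes p)+l_p(Y)\big),$$
with $l_p$ linear. If $\sigma(N,Y)=0$, then the first component gives $Y=0$ and the second gives $N=0$. Hence $A^*A$ is elliptic in the sense of Douglis and Nirenberg, with symbol $\sigma^*\sigma$. It is formally self-adjoint, with kernel $\ker A$.

Put
$$\|(N,Y)\|_s=\|N\|_{H^{s+4}}+\|Y\|_{H^{s+3}},\qquad|(N,Y)|_s=\|N\|_{H^s}+\|Y\|_{H^{s+1}}.$$
Then $A^*A+\mathrm{pr}$ is an isomorphism from the completion for $\|\cdot\|_0$ to the completion for $|\cdot|_0$. The same holds for $L_z$ if the coefficients are $C^1$-close, with a uniform estimate $\|\xi\|_0\le\mathrm{const}\,|L_z\xi|_0$. By elliptic regularity, $L_z$ is invertible on $F$.

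The tame estimate follows as in [18, II.3.3]. Let $m_s$ be one plus the $C^{s+1}$-norm of $z$ and of the coefficients of $L$. Apply the uniform estimate to the derivatives of $\xi=L_z^{-1}\eta$, and commute these derivatives with $L$. This gives
$$\|\xi\|_s\le\mathrm{const}_s\Big(|\eta|_s+\sum_{r<s}m_{s-r}\|\xi\|_r\Big).$$
Since $m_0$ is bounded, induction and interpolation yield
$$\|\xi\|_s\le\mathrm{const}_s\big(|\eta|_s+m_s|\eta|_0\big).$$
Together with the resolvent identity, this shows that the family of inverses is continuous and tame. It is then tame smooth by [18, II.3.1.1]. ∎
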